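\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\mD}{{\mathcal D}}
\newcommand{\mA}{{\mathcal A}}
\newcommand{\mB}{{\mathcal B}}
\newcommand{\mT}{{\mathcal T}}
\newcommand{\wW}{\widetilde W}
\newcommand{\wE}{\widetilde E}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A two weight $T1$ theorem for matrix measures on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the pairs of matrix measures on the line for which the Hilbert transform is bounded between the associated $L_2$ spaces. The conditions are a Poisson $A_2$ condition and testing on constant vectors localized to intervals. This extends the two weight theorem of Lacey, Sawyer, Shen, Uriarte-Tuero and Hyt\"onen from scalar to matrix measures, by a different and short proof. The conditions are sufficient for every Calder\'on--Zygmund kernel with Lipschitz regularity. As an application we characterize the two weight inequality for the commutator $[b,H]$, for arbitrary measures.
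\end{abstract}

\keywords{$T1$ theorem, paraproduct, matrix weight, two weight inequality, Carleson embedding}
\subjclass[2010]{42B20, 42A50, 47B47}
\maketitle

\section{Introduction}

The $T1$ theorem of David and Journ\'e~\cite{DJ} rests on a paraproduct. To see how, let $T$ be a singular integral on $\R$, let $E_k$ average over the dyadic intervals of length $2^{-k}$, and put $\Delta_k=E_{k+1}-E_k$. Then
\begin{equation}\label{eq:split}
 T=\sum_k\Delta_kTE_k+\sum_kE_kT\Delta_k+\sum_k\Delta_kT\Delta_k .
\end{equation}
The last sum involves one scale at a time, and the second is dual to the first. In the first sum one replaces $E_kf$, as seen from an interval $I$, by the average $E_If$ of $f$ over $I$. This produces the paraproduct $\sum_I\Delta_I(T1)E_If$, which Carleson's embedding theorem controls by the action of $T$ on constants.

For vector valued functions and a matrix weight $W$, the natural average is $E_If=W(I)^{-1}\int_I dWf$. Paraproducts built from such averages arise when the solution of the Kato problem~\cite{AHLMT} is carried over to degenerate equations~\cite{ARR}. Ros\'en~\cite{Ro} reduced their estimation to testing, by a local $Tb$ theorem whose stopping time argument needs a matrix $A_\infty$ condition. For testing on constants, Culiuc and Treil~\cite{CT} showed that no condition on the weight is needed. Bickel, Culiuc, Treil and Wick~\cite{BCTW} went on to prove a two weight testing theorem for well localized operators, which are dyadic models of singular integrals, removing an $A_2$ hypothesis from \cite{BW}.

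It remains to treat the singular integrals themselves. For general measures the replacement of $E_kf$ by $E_If$ is no longer a small error, and this is a serious obstacle even for scalar measures and the Hilbert transform. That case was a conjecture of Nazarov, Treil and Volberg, see \cite{Vo}, which was proved by Lacey, Sawyer, Shen and Uriarte-Tuero~\cite{LSSU} and Lacey~\cite{La}. Their proof uses positivity, through the monotonicity of the kernel and through stopping times for averages of $|f|$. Matrix measures offer no evident substitute, and related estimates with absolute values are false for them \cite{DPS,NPST}. As far as we know, the matrix problem has been open. We solve it in this paper.

A \emph{matrix measure} $W$ is a Borel measure on $\R$, finite on compact sets, whose values are positive semidefinite complex $N\times N$ matrices. The space $L_2(W)$ has the norm $\|f\|_W^2=\int(dWf,f)$. For an interval $I$ with centre $c_I$ we put
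$$
 p_I(y):=\frac{|I|^2}{|I|^2+(y-c_I)^2},
$$
and for two matrix measures $W,V$ we define the Poisson $A_2$ constant $\mA$ by
$$
 \mA^2:=\sup_I\frac1{|I|^2}\iint_{x\ne y}p_I(x)p_I(y)\,\tr\big(dV(x)dW(y)\big).
$$
If the measures have no common point masses, then $\mA$ is comparable to the familiar quantity $\sup_{\operatorname{Im}z>0}|V(z)^{1/2}W(z)^{1/2}|$ formed from their Poisson extensions.

\begin{thm}\label{thm:main}
Let $W$ and $V$ be $N\times N$ matrix measures on $\R$. Let $K:\R^2\to\C$ be a bounded Borel function, of class $C^1$ off the diagonal, with
$$
 |K(x,y)|\le|x-y|^{-1},\qquad |\partial_xK(x,y)|,\ |\partial_yK(x,y)|\le|x-y|^{-2}.
$$
For compactly supported $f$ and $g$, put
$$
 Tf(x):=\int K(x,y)\,dW(y)f(y),\qquad T^*g(y):=\int\overline{K(x,y)}\,dV(x)g(x).
$$
Let $\mT=\mT(T)$ be the least constant such that
\begin{gather*}
 \|1_IT(1_Ie)\|_V\le\mT\,\|1_Ie\|_W,\\
 \|1_IT^*(1_Ie)\|_W\le\mT\,\|1_Ie\|_V,
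\end{gather*}
for all bounded intervals $I$ and all $e\in\C^N$. Then
$$
 \|T\|_{L_2(W)\to L_2(V)}\le C_N(\mA+\mT),
$$
where $C_N$ depends only on $N$.
\end{thm}

The boundedness of $K$ is a qualitative assumption, which expresses that we work with truncated kernels. Let $H_\epsilon$ denote the operator with kernel $(x-y)/((x-y)^2+\epsilon^2)$. For these truncations of the Hilbert transform, the conditions are also necessary.

\begin{thm}\label{thm:hilbert}
For all $N\times N$ matrix measures $W$ and $V$ on $\R$,
$$
 \sup_{\epsilon>0}\|H_\epsilon\|_{L_2(W)\to L_2(V)}\approx\mA+\sup_{\epsilon>0}\mT(H_\epsilon),
$$
with constants depending only on $N$.
\end{thm}

The following cases were known before.
\begin{itemize}
\item[(i)] For $N=1$, Theorem~\ref{thm:hilbert} is the result of \cite{LSSU,La}, as extended by Hyt\"onen~\cite{Hy} to measures with common point masses.
\item[(ii)] For $dW=w\,dx$ and $dV=w^{-1}dx$, the $A_2$ condition alone suffices for the Hilbert transform, by Treil and Volberg~\cite{TV}.
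\item[(iii)] For $N=1$ and general kernels, Theorem~\ref{thm:main} was known under an additional pivotal or energy condition on the measures. See \cite{Vo} and Sawyer, Shen and Uriarte-Tuero~\cite{SSU}.
\end{itemize}
The necessity of a Poisson $A_2$ condition for matrix measures is also known, see \cite{BCTW} and Liaw and Treil~\cite{LT}. What is new is the sufficiency.

Our measures may have rank one, and so the theorems also apply to scalar operators with kernels $\sum_j\eta_j(x)\xi_j(y)/(x-y)$. We record the simplest example, which Bloom~\cite{Bl} treated when both measures come from $A_2$ weights.

\begin{cor}\label{cor:comm}
Let $\sigma$ and $\rho$ be Radon measures on $\R$ and let $b\in L_2^{\rm loc}(\sigma+\rho)$. The commutators $[b,H_\epsilon]$ are uniformly bounded from $L_2(\sigma)$ to $L_2(\rho)$ if and only if
$$
 \sup_I\frac1{|I|^2}\iint|b(x)-b(y)|^2p_I(x)p_I(y)\,d\rho(x)d\sigma(y)<\infty,
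$$
they are uniformly bounded on the functions $1_I(\alpha+\beta\bar b)$, and their adjoints are uniformly bounded on the functions $1_I(\alpha+\beta b)$. Here $I$ is any bounded interval and $\alpha,\beta\in\C$.
\end{cor}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. The main idea is to subtract from $E_kf$ an average $G_If$ which has Poisson tails, and to write
\begin{equation}\label{eq:three}
 E_kf=G_If+1_I(E_If-G_If)+1_{I^c}(E_kf-G_If).
\end{equation}
The last term is now a true error, controlled by $\mA$ and the square function estimate in Proposition~\ref{prop:bessel}. The first two terms give two paraproducts. One is built from Poisson averages. The other is built from $E_If-G_If$, which turns out to be a damped martingale. Both obey Carleson embedding theorems for arbitrary matrix measures, as we show in Section~\ref{sec:embed} by adapting the Bellman function and the interpolation device of \cite{CT}. The testing condition for the second paraproduct is read off from \eqref{eq:three} itself. No stopping times or energy conditions appear.

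Bellman functions of Poisson extensions have been used for the scalar problem before, see \cite{NV}. The random grids and the removal of bad intervals come from Nazarov, Treil and Volberg~\cite{NTV}, although our notion of a bad interval depends on the measure. Section~\ref{sec:hardy} contains a Hardy inequality from linear algebra which we need along the way.

The argument is one-dimensional, since it uses that the derivatives of $K$ decay exactly like the Poisson kernel in $\mA$. We do not treat $\R^n$ or kernels which are only H\"older continuous, and we have not tried to optimize $C_N$.

\section{Dyadic grids and averages}\label{sec:grids}

For a positive semidefinite matrix $A$ we write $A[v]:=(Av,v)$, so that $\|f\|_W^2=\int dW[f]$. The densities of $W$ and $V$ with respect to their traces $\sigma$ and $\rho$ are denoted $\dot W$ and $\dot V$. Implicit constants depend only on $N$ and on two parameters $\Lambda$ and $r$, which are fixed in Section~\ref{sec:proof} in terms of $N$.

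In this section and the next, $W$ has compact support. Every value of $W$ vanishes on the orthogonal complement of the range $X$ of $W(\R)$. We therefore take functions in $L_2(W)$ to be $X$-valued, and we take all inverses on $X$. If $\phi>0$ is bounded and $|\kappa|\le\phi$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
 \Big|\Big(\int\phi\,dW\Big)^{-1/2}\int\kappa\,dWf\Big|^2\le\int\phi\,dW[f].
\end{equation}

Let $\beta_j$, $j\in\Z$, be independent and uniformly distributed in $\{0,1\}$. The random grid $\mD=\bigcup_k\mD_k$ is given by
$$
 \mD_k:=\Big\{2^{-k}[n,n+1)+\sum_{j>k}\beta_j2^{-j}\ :\ n\in\Z\Big\}.
$$
The set $Z_k$ of endpoints of the intervals in $\mD_k$ is a uniformly distributed translate of $2^{-k}\Z$. Almost surely every bounded set lies in an interval of $\mD$, and we consider only such grids. We write $I^{(j)}$ for the $j$th ancestor of $I\in\mD$. We often use that $\sum_{I\in\mD_k}p_I\lesssim1$, and that $p_I(y)\approx p_I(y')$ when $|y-y'|\le|I|$.

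Three averages of $f\in L_2(W)$ are needed. For $I\in\mD$, let $E_If\in X$ be any solution of $W(I)E_If=\int_IdWf$. Then $E_kf:=\sum_{I\in\mD_k}1_IE_If$ defines an orthogonal projection in $L_2(W)$. Put $\Delta_k:=E_{k+1}-E_k$, and $\Delta_I:=1_I\Delta_k$ for $I\in\mD_k$. The $\Delta_I$ are mutually orthogonal projections, whose sum is the projection onto the orthogonal complement of the constants.

For an arbitrary interval $I$, the Poisson average is
$$
 \wE_If:=\wW_I^{-1}\int p_I\,dWf,\qquad\text{where }\wW_I:=\int p_I\,dW.
$$
Its dyadic counterpart, for $I\in\mD$, is
$$
 G_If:=S_I^{-1}\int q_I\,dWf,\qquad\text{where } q_I:=\sum_{j\ge0}4^{-j}1_{I^{(j)}},\quad S_I:=\int q_I\,dW.
$$
We have $0<q_I\le3p_I$. There is no pointwise converse, but for most intervals there is an integrated one.

\begin{defn}
An interval $I\in\mD_k$ is \emph{regular} for $W$ if
\begin{itemize}
\item[(i)] $\wW_I\le\Lambda S_I$, and
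\item[(ii)] $\int_{\dist(y,Z_k)<\delta|I|}p_I(y)\,dW(y)\le\Lambda\delta^{1/2}\,\wW_I$ for all $0<\delta\le1$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:prob}
For $0<\epsilon<1$ there is $\Lambda=\Lambda(\epsilon,N)$ such that, for all $x\in\R$ and $k\in\Z$, the interval $I\in\mD_k$ which contains $x$ is regular with probability at least $1-\epsilon$.
\end{lem}

\begin{proof}
Let $Q$ be the interval with centre $x$ and length $\ell=2^{-k}$, so that $p_I\approx p_Q$. Suppose that $\phi\ge0$ is a random function with $\E\phi(y)\le c$ for all $y$. Then $\E\tr(\wW_Q^{-1}\int\phi p_Q\,dW)\le cN$. Hence, with probability at least $1-\epsilon/2$,
\begin{equation}\label{eq:cheb}
 \int\phi\,p_Q\,dW\le\frac{2cN}\epsilon\,\wW_Q.
\end{equation}
Taking $\phi(y)=(\ell/\dist(y,Z_k))^{1/2}$ and $c=3$, we obtain (ii).

For (i), let $t=8N/\epsilon$. Put $\phi(y)=0$ if $x$ and $y$ lie in a common interval of $\mD$ of length at most $t(\ell+|x-y|)$, and $\phi(y)=1$ otherwise. We can take $c=2/t$, and then the constant in \eqref{eq:cheb} is $1/2$. Where $\phi=0$ we have $q_I\ge p_Q/(2t^2)$. Thus $S_I\ge\wW_Q/(4t^2)$.
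\end{proof}

By a \emph{bump} for $I\in\mD_k$ we mean a function $\kappa:\R\to\C$ with $|\kappa|\le p_I$, which on each interval of $\mD_k$ is Lipschitz with $|\kappa'|\le p_I/|I|$. It may jump on $Z_k$. For example, $q_I/3$ is a bump.

\begin{prop}\label{prop:bessel}
Fix a grid $\mD$, and a bump $\kappa_I$ for each regular $I\in\mD$. Then
\begin{gather}
 \sum_{I\text{ regular}}\Big|\wW_I^{-1/2}\int\kappa_I\,dW(f-G_If)\Big|^2\lesssim\|f\|_W^2,\label{eq:b1}\\
 \sum_k\sum_{I\in\mD_k\text{ regular}}\Big|\wW_I^{-1/2}\int\kappa_I\,dW(E_kf-G_If)\Big|^2\lesssim\|f\|_W^2.\label{eq:b2}
\end{gather}
\end{prop}

\begin{proof}
We may assume that only finitely many $\kappa_I$ are non-zero. Let $L_If$ be the vector whose norm appears in \eqref{eq:b1}, and let $L_k$ be the family of the $L_I$ with $I\in\mD_k$ regular. For such $I$ we have $S_I\approx\wW_I$, so \eqref{eq:cs} gives $|L_If|^2\lesssim\int p_I\,dW[f]$. Since $L_I$ annihilates constants,
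\begin{equation}\label{eq:osc}
 |L_If|^2\lesssim\inf_{c\in X}\int p_I\,dW[f-c].
\end{equation}
The adjoint is $L_I^*v=\bar\kappa_Ib-q_Ib'$, where $b=\wW_I^{-1/2}v$ and $b'=S_I^{-1}\int\bar\kappa_I\,dWb$. By \eqref{eq:cs} again, $\wW_I[b]+\wW_I[b']\lesssim|v|^2$.

Let $m\le k$, and let $F=\sum_Q\psi_Qb_Q$ be a finite sum over regular $Q\in\mD_m$, with bumps $\psi_Q$ and vectors $b_Q$. We claim that
\begin{equation}\label{eq:claim}
 \sum_{I\in\mD_k}\inf_c\int p_I\,dW[F-c]\lesssim2^{(m-k)/5}\sum_Q\wW_Q[b_Q].
\end{equation}
Together with \eqref{eq:osc} and the formula for the adjoint, this gives $\|L_kL_m^*\|\lesssim2^{-|k-m|/10}$, and \eqref{eq:b1} follows by Schur's test.

To prove \eqref{eq:claim}, write $\ell=2^{-k}$, $L=2^{-m}$ and $\delta=(\ell/L)^{2/5}$. We split $F$ using
$$
 \eta(y):=\min\big(1,\dist(y,Z_m)/(\delta L)\big).
$$
For $(1-\eta)F$ we take $c=0$. Since $\dot W[F]\lesssim\sum_Qp_Q\dot W[b_Q]$ pointwise, regularity bounds the contribution of this part by $\delta^{1/2}\sum_Q\wW_Q[b_Q]$.

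For $\eta F$ we take $c=(\eta F)(c_I)$. The function $\eta\psi_Q$ is Lipschitz on all of $\R$, and
$$
 |(\eta\psi_Q)(y)-(\eta\psi_Q)(c_I)|\lesssim\delta^{-1}\min(1,|y-c_I|/L)\big(p_Q(y)+p_Q(c_I)\big).
$$
Cauchy--Schwarz in $Q$ yields
$$
 p_I(y)\,\dot W(y)[(\eta F)(y)-c]\lesssim\frac{\delta^{-2}\ell^2}{L^2+(y-c_I)^2}\sum_Q\big(p_Q(y)+p_Q(c_I)\big)\dot W(y)[b_Q].
$$
We compare the sum over $I\in\mD_k$ with an integral. By the semigroup property of the Poisson kernel,
$$
 \sum_{I\in\mD_k}\frac{\ell^2}{L^2+(y-c_I)^2}\big(p_Q(y)+p_Q(c_I)\big)\lesssim\frac\ell L\,p_Q(y).
$$
So this part contributes $\delta^{-2}(\ell/L)\sum_Q\wW_Q[b_Q]$, and \eqref{eq:claim} follows.

For \eqref{eq:b2}, write $f-E_kf=\sum_{j\ge k}\Delta_jf$. Since $\int_JdW\Delta_jf=0$ for $J\in\mD_j$, we may subtract $\kappa_I(c_J)$ from $\kappa_I$ on each such $J$. By \eqref{eq:cs},
$$
 \sum_{I\in\mD_k}\Big|\wW_I^{-1/2}\int\kappa_I\,dW\Delta_jf\Big|^2\lesssim4^{k-j}\sum_{I\in\mD_k}\int p_I\,dW[\Delta_jf]\lesssim4^{k-j}\|\Delta_jf\|_W^2 .
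$$
Young's inequality and \eqref{eq:b1} complete the proof.
\end{proof}

\section{Matrix measures and Carleson embeddings}\label{sec:embed}

In this section we prove one embedding theorem for each of the first two terms in \eqref{eq:three}. The grid $\mD$ is fixed. In both proofs a Bellman function controls a penalized version of the average, and the following lemma removes the penalty. It is a form of the polynomial argument of Culiuc and Treil~\cite{CT}.

\begin{lem}\label{lem:extra}
Let $0\le m\le M\le cA$ be matrices of size at most $N$, and let $u$ be a vector. For $s=1,\dots,N$, let $h_s$ minimize $A[u-h]+sM[h]$ over all $h$. Then
$$
 m[u]\le C(c,N)\sum_{s=1}^Nm[h_s].
$$
\end{lem}

\begin{proof}
All three forms vanish on the null space of $A$, so we may pass to the quotient and use $A$ as inner product. Then $h_s=(1+sB)^{-1}u$, where $0\le B\le c$. The function $\pi(s)=\det(1+sB)(1+sB)^{-1}u$ is a polynomial of degree less than $N$. Hence $u=\pi(0)$ is a linear combination of $\pi(1),\dots,\pi(N)$, with coefficients which depend only on $N$. It remains to note that $\det(1+sB)\le(1+cN)^N$.
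\end{proof}

\begin{prop}\label{prop:poisson}
Let $\mu_I\ge0$ be matrices, indexed by the regular intervals $I\in\mD$, such that
\begin{equation}\label{eq:pcarl}
 \sum_{|I|\le|Q|}p_Q(c_I)\,\mu_I\le\wW_Q\qquad\text{for all intervals }Q\subset\R.
\end{equation}
Then $\sum_I\mu_I[G_If]\lesssim\|f\|_W^2$ for all $f\in L_2(W)$.
\end{prop}

\begin{proof}
We may assume that only finitely many $\mu_I$ are non-zero, and we put $\mu_I=0$ for irregular $I$. Let $P_t(x)=t/(\pi(t^2+x^2))$ and $t_k=2^{-k}$. Define
$$
 m_k:=\sum_{I\in\mD_k}\frac{\mu_I}{|I|}1_I,\qquad M_k:=m_k+\sum_{j>k}P_{t_k-t_j}*m_j,\qquad W_k:=P_{t_k}*W.
$$
Then $M_k=m_k+P_{t_{k+1}}*M_{k+1}$. Let $Q(x,k)$ be the interval with centre $x$ and length $t_k$. Since $t_k/2\le t_k-t_j\le t_k$ for $j>k$, condition \eqref{eq:pcarl} for $Q(x,k)$ shows that $M_k(x)\lesssim W_k(x)$.

For $s\in\{1,\dots,N\}$, consider
$$
 \mB_k(x):=\min_{h\in X}\Big(\int P_{t_k}(x-y)\,dW(y)[f(y)-h]+sM_k(x)[h]\Big),
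$$
and let $h_k^s(x)$ be the minimizer. We have $P_{t_k}=P_{t_{k+1}}*P_{t_{k+1}}$. Using $h_k^s(x)$ as a competitor at every point of level $k+1$, we therefore get
$$
 \mB_k(x)\ge s\,m_k(x)[h_k^s(x)]+(P_{t_{k+1}}*\mB_{k+1})(x).
$$
The competitor $h=0$ shows that $0\le\int\mB_k\,dx\le\|f\|_W^2$. Integrating and summing over $k$, we obtain $\sum_k\int m_k[h_k^s]\,dx\le\|f\|_W^2$.

Up to a term independent of $h$, the integral in the definition of $\mB_k(x)$ equals $W_k(x)[\wE_{Q(x,k)}f-h]$. Thus Lemma~\ref{lem:extra} applies at each point. With $I_\theta:=I+\theta|I|$, it gives
$$
 \int_{-1/2}^{1/2}\sum_I\mu_I[\wE_{I_\theta}f]\,d\theta\lesssim\|f\|_W^2.
$$
Finally, $\mu_I\le\wW_I\approx\wW_{I_\theta}$, and
$$
 \wW_{I_\theta}(\wE_{I_\theta}f-G_If)=\int p_{I_\theta}\,dW(f-G_If).
$$
A fixed multiple of $p_{I_\theta}$ is a bump for $I$. So \eqref{eq:b1} gives $\sum_I\mu_I[\wE_{I_\theta}f-G_If]\lesssim\|f\|_W^2$, uniformly in $\theta$.
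\end{proof}

\begin{prop}\label{prop:damped}
Let $0\le\nu_I\le W(I)$ be matrices, indexed by $I\in\mD$. Assume that
\begin{equation}\label{eq:dtest}
 \sum_{I\subset Q}\nu_I[E_If-G_If]\le\|f\|_W^2\qquad\text{whenever } f=1_Qe,\quad Q\in\mD,\quad e\in X.
\end{equation}
Then $\sum_I\nu_I[E_If-G_If]\lesssim\|f\|_W^2$ for all $f\in L_2(W)$.
\end{prop}

\begin{proof}
Again we may assume that only finitely many $\nu_I$ are non-zero. Write $u_I:=E_If-G_If$ and $d_I:=E_If-E_{I^{(1)}}f$. From $q_I=1_I+\frac14q_{I^{(1)}}$ we get
$$
 S_I=W(I)+\tfrac14S_{I^{(1)}},\qquad S_IG_If=W(I)E_If+\tfrac14S_{I^{(1)}}G_{I^{(1)}}f.
$$
This leads to the recursion
\begin{equation}\label{eq:rec}
 u_I=\Gamma_I(u_{I^{(1)}}+d_I),\qquad\text{where }\Gamma_I:=\tfrac14S_I^{-1}S_{I^{(1)}}=1-S_I^{-1}W(I).
\end{equation}
The matrix $\Gamma_I$ is a contraction in two senses:
\begin{equation}\label{eq:contr}
 W(I)[\Gamma_Iv]\le W(I)[v],\qquad S_I[\Gamma_Iv]\le\tfrac14S_{I^{(1)}}[v].
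\end{equation}
The first inequality follows by diagonalizing $W(I)\le S_I$ simultaneously, and the second from $S_I^{-1}\le4S_{I^{(1)}}^{-1}$.

For $I\subset Q$, let $\Gamma_{I,Q}:=\Gamma_I\Gamma_{I^{(1)}}\cdots$ be the product over the dyadic intervals $J$ with $I\subset J\subsetneq Q$. Define
$$
 M_Q[v]:=\sum_{I\subset Q}\nu_I[\Gamma_{I,Q}v].
$$
We first show that $M_Q\lesssim W(Q)$. Since $\nu_I\le S_I$ and each interval has two children, the second inequality in \eqref{eq:contr} gives $M_Q\le2S_Q$. Now take $f=1_Qe$, with $E_If=e$ for $I\subset Q$. By \eqref{eq:rec} we have $u_I=\Gamma_{I,Q}(e-a)$ for $I\subset Q$, where
$$
 a:=G_Qf=\tfrac43S_Q^{-1}W(Q)e.
$$
Thus \eqref{eq:dtest} says that $M_Q[e-a]\le W(Q)[e]$. Also $M_Q[a]\le2S_Q[a]\lesssim W(Q)[e]$. Hence $M_Q[e]\lesssim W(Q)[e]$.

Let now $f$ be arbitrary. For $s\in\{1,\dots,N\}$, consider
$$
 \mB_Q:=\min_{h\in X}\big(W(Q)[u_Q-h]+sM_Q[h]\big),
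$$
and let $h=h_Q^s$ be a minimizer. For the two children $I$ of $Q$ we use $\Gamma_Ih$ as a competitor. By \eqref{eq:rec} and \eqref{eq:contr},
\begin{align*}
 \sum_I\mB_I&\le\sum_I\big(W(I)[u_Q-h+d_I]+sM_I[\Gamma_Ih]\big)\\
 &=\mB_Q+\|\Delta_Qf\|_W^2-s\,\nu_Q[h].
\end{align*}
Here we used that $\sum_IW(I)d_I=0$ and $\sum_IW(I)[d_I]=\|\Delta_Qf\|_W^2$. Choose $Q_0\in\mD$ containing the support of $W$ and all $I$ with $\nu_I\neq0$. Then $u_{Q_0}=0$, so $\mB_{Q_0}=0$. Summing over $Q\subset Q_0$ gives $\sum_Q\nu_Q[h_Q^s]\le\|f\|_W^2$, and Lemma~\ref{lem:extra} completes the proof.
\end{proof}

\section{Testing and paraproducts}\label{sec:proof}

In this section we prove the results stated in the introduction. Restricting both measures to a compact interval does not increase $\mA$ or $\mT$. For Theorem~\ref{thm:main} we may therefore assume that $W$ and $V$ have compact support, and then $\|T\|<\infty$ since $K$ is bounded. After multiplying $V$ by a constant, we may also assume that $\mA+\mT\le1$. We must show that $\|T\|\lesssim1$.

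The condition $\mA\le1$ enters through two lemmas.

\begin{lem}\label{lem:osc}
Let $J\subset I$ be intervals and let $F:J\to X$ be a bounded Borel function. Then there is a vector $c$ such that
$$
 \|1_J(F-c)\|_V\lesssim|I|\sup_{x\in J}|\wW_I^{-1/2}F(x)|.
$$
\end{lem}

\begin{proof}
Let $\Phi:=\wW_I^{-1/2}F$ on $J$ and $\Phi:=0$ elsewhere. With $c:=\int p_I\,dW\,\wW_I^{-1/2}\Phi$, we have for $x\in J$ that
$$
 F(x)-c=\int_{y\ne x}p_I(y)\,dW(y)\,\wW_I^{-1/2}\big(\Phi(x)-\Phi(y)\big).
$$
Since $\int p_I|\dot W^{1/2}\wW_I^{-1/2}|^2d\sigma\le N$, Cauchy--Schwarz gives
$$
 \dot V(x)[F(x)-c]\le4N\sup|\Phi|^2\int_{y\ne x}p_I(y)\tr\big(\dot V(x)dW(y)\big).
$$
Now integrate over $J$, where $p_I\ge4/5$, and use that $\mA\le1$.
\end{proof}

\begin{lem}\label{lem:hardy}
For every $z\in\R$,
$$
 \iint_{x\ne y}\frac{|(\dot W(y)f(y),\dot V(x)g(x))|}{|x-z|+|y-z|}\,d\sigma(y)d\rho(x)\lesssim\|f\|_W\|g\|_V.
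$$
\end{lem}

\begin{proof}
By monotone convergence, we may add $\ell>0$ to the denominator if we prove a bound independent of $\ell$. Put
\begin{equation}\label{eq:annuli}
 B_j:=(z-2^j\ell,z+2^j\ell),\qquad U_0:=B_0,\qquad U_j:=B_j\setminus B_{j-1}\quad(j\ge1).
\end{equation}
By symmetry it suffices to consider $x\in U_i$ and $y\in U_j$ with $i\le j$. By Cauchy--Schwarz, this part of the integral is at most a constant times $k_{ij}\|1_{U_j}f\|_W\|1_{U_i}g\|_V$, where
$$
 k_{ij}^2:=(2^j\ell)^{-2}\iint_{U_i\times U_j,\ x\ne y}\tr\big(dV(x)dW(y)\big).
$$
The condition $\mA\le1$ for the interval $B_m$ gives $k_{mm}\lesssim1$ and $\sum_{i<m\le j}k_{ij}^2\lesssim1$. Write
$$
 V(U_i)=\sum_{a=1}^N\eta_{i,a}\eta_{i,a}^*,\qquad(2^j\ell)^{-2}W(U_j)=\sum_{b=1}^N\xi_{j,b}\xi_{j,b}^*.
$$
For $i<j$ we then have $k_{ij}^2=\sum_{a,b}|(\eta_{i,a},\xi_{j,b})|^2$. For each $a$ and $b$, apply Proposition~\ref{prop:hardy} below to the vectors $e_i(j)=(\eta_{i,a},\xi_{j+1,b})$. It shows that $(k_{ij})_{i\le j}$ is bounded on $\ell_2$.
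\end{proof}

Taking $z$ to be each of the endpoints of a bounded interval $I$, we see that the local testing condition improves to
\begin{equation}\label{eq:global}
 \|T(1_Ie)\|_V\lesssim\|1_Ie\|_W.
\end{equation}

We use two grids, $\mD$ for $W$ and $\mD'$ for $V$, and we mark with a prime the projections in $L_2(V)$. Fix $r=11$, and fix $\Lambda=\Lambda(10^{-3},N)$ as in Lemma~\ref{lem:prob}.

Let $J\in\mD'$, and let $I$ be an interval with $3J\subset I$ and $|I|\le2^r|J|$. For $x\in J$, the function
$$
 \kappa_x(y):=|I|\big(K(x,y)-K(c_J,y)\big)1_{I^c}(y)
$$
satisfies $|\kappa_x|\lesssim p_I$, and $|\kappa_x'|\lesssim p_I/|I|$ away from the endpoints of $I$. The projection $\Delta_J'$ sees only values on $J$ and annihilates constants. So Lemma~\ref{lem:osc} and \eqref{eq:cs} give
\begin{equation}\label{eq:far}
 \|\Delta_J'T(1_{I^c}h)\|_V^2\lesssim\sup_{x\in J}\Big|\wW_I^{-1/2}\int\kappa_x\,dWh\Big|^2\lesssim\int p_I\,dW[h].
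\end{equation}

For $I\in\mD$ regular, let $\Pi_I$ be the sum of the $\Delta_J'$ over all $J\in\mD'$ with $|J|=2^{-r}|I|$ and $3J\subset I$. For irregular $I$, let $\Pi_I=0$. The $\Pi_I$ are mutually orthogonal projections in $L_2(V)$. Each $\Pi_I$ sees only values on $I$ and annihilates constants. Below, a vector $e$ is identified with a constant function on $\R$.

\begin{lem}\label{lem:carl}
For all intervals $Q\subset\R$ and all vectors $e$,
$$
 \sum_{I\in\mD,\ |I|\le|Q|}p_Q(c_I)\,\|\Pi_ITe\|_V^2\lesssim\wW_Q[e].
$$
\end{lem}

\begin{proof}
We use the notation \eqref{eq:annuli} with $z=c_Q$ and $\ell=|Q|$. Let $U_j^*$ be the union of the $I\in\mD$ with $|I|\le\ell$ and $c_I\in U_j$. It is contained in the union of $U_j$ and the adjacent annuli. Up to a constant, $Te$ equals $T(1_{B_{j+2}}e)+F_j$, where
$$
 F_j(x):=\int_{B_{j+2}^c}\big(K(x,y)-K(z,y)\big)\,dW(y)e.
$$
The sum to be estimated is therefore at most a constant times
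$$
 \sum_{j\ge0}4^{-j}\|1_{U_j^*}T(1_{B_{j+2}}e)\|_V^2+\sum_{j\ge0}4^{-j}\|1_{U_j^*}F_j\|_V^2.
$$
By testing, the first sum is at most $\sum_j4^{-j}W(B_{j+2})[e]\lesssim\wW_Q[e]$. For $x\in U_j^*$ and $y\notin B_{j+2}$ we have $x\ne y$ and
$$
 2^{-j}|K(x,y)-K(z,y)|\lesssim\frac\ell{|y-z|^2}\lesssim\frac{p_Q(y)^{1/2}}{|x-z|+|y-z|}.
$$
The sets $U_j^*$ are disjoint when $j$ runs through a residue class modulo $3$. By duality and Lemma~\ref{lem:hardy}, the second sum is thus at most a constant times $\|p_Q^{1/2}e\|_W^2=\wW_Q[e]$.
\end{proof}

We can now estimate the first sum in \eqref{eq:split}.

\begin{prop}\label{prop:key}
For every pair of grids and every $f\in L_2(W)$,
$$
 \sum_k\sum_{I\in\mD_k}\|\Pi_ITE_kf\|_V^2\lesssim\|f\|_W^2.
$$
\end{prop}

\begin{proof}
For $I\in\mD_k$, the identity \eqref{eq:three} gives $\Pi_ITE_kf=\alpha_I+\beta_I+\gamma_I$, where
\begin{gather*}
 \alpha_I:=\Pi_IT(G_If),\qquad\beta_I:=\Pi_IT\big(1_I(E_If-G_If)\big),\\
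 \gamma_I:=\Pi_IT\big(1_{I^c}(E_kf-G_If)\big).
\end{gather*}
By Lemma~\ref{lem:carl}, a fixed multiple of the forms $\mu_I[e]:=\|\Pi_ITe\|_V^2$ satisfies \eqref{eq:pcarl}. Proposition~\ref{prop:poisson} gives $\sum_I\|\alpha_I\|_V^2\lesssim\|f\|_W^2$.

To $\gamma_I$ we apply the first inequality in \eqref{eq:far}, for each of the at most $2^r$ intervals $J$ which make up $\Pi_I$. For each regular $I$, choose $J$ and $x\in J$ which attain the largest of these suprema up to a factor $2$. A fixed multiple of the corresponding $\kappa_x$ is a bump for $I$, so \eqref{eq:b2} gives $\sum_I\|\gamma_I\|_V^2\lesssim\|f\|_W^2$.

It remains to treat $\|\beta_I\|_V^2=\nu_I[E_If-G_If]$, where
$$
 \nu_I[e]:=\|\Pi_IT(1_Ie)\|_V^2\le W(I)[e].
$$
Consider first $f=1_Qe$ with $Q\in\mD$. If $I\in\mD_k$ and $I\subset Q$, then $E_kf=f$, and so $\beta_I=\Pi_ITf-\alpha_I-\gamma_I$. By the two estimates just proved and by testing,
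$$
 \sum_{I\subset Q}\|\beta_I\|_V^2\lesssim\|1_QTf\|_V^2+\|f\|_W^2\lesssim\|f\|_W^2.
$$
Thus a fixed multiple of the $\nu_I$ satisfies the hypotheses of Proposition~\ref{prop:damped}. We conclude that $\sum_I\|\beta_I\|_V^2\lesssim\|f\|_W^2$ for all $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose unit vectors $f\in L_2(W)$ and $g\in L_2(V)$ with $|\langle Tf,g\rangle_V|\ge\|T\|/2$. Let $\mD$ and $\mD'$ be independent random grids. Call $J\in\mD'$ \emph{good} if the interval $I\in\mD$ of length $2^r|J|$ which contains $c_J$ is regular for $W$ and contains $3J$. Define good intervals in $\mD$ in the same way, with $(W,\mD)$ and $(V,\mD')$ interchanged. All other intervals are \emph{bad}. Write
$$
 f=f_0+f_{\rm good}+f_{\rm bad},\qquad g=g_0+g_{\rm good}+g_{\rm bad},
$$
where $f_0$ and $g_0$ are the projections onto the constants, and the other terms collect the martingale differences of the good and of the bad intervals.

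By Lemma~\ref{lem:prob}, given its own grid, an interval is bad with probability at most $10^{-3}+3\cdot2^{-r}<1/400$. Hence $\E(\|f_{\rm bad}\|_W^2+\|g_{\rm bad}\|_V^2)<1/200$, and we can fix grids for which both norms are at most $1/10$. The constant terms are controlled by testing on an interval which contains both supports. We get
$$
 \tfrac12\|T\|\le2+\tfrac15\|T\|+|\langle Tf_{\rm good},g_{\rm good}\rangle_V|.
$$
Since $\|T\|<\infty$, it suffices to prove that $|\langle Tf,g\rangle_V|\lesssim\|f\|_W\|g\|_V$ when $f$ and $g$ are finite sums of martingale differences over good intervals.

For such $f$ and $g$, we split
$$
 \langle Tf,g\rangle_V=\sum_{j,k}\langle T\Delta_jf,\Delta_k'g\rangle_V
$$
according to whether $j<k-r$, $k<j-r$ or $|j-k|\le r$. The first part equals
$$
 \sum_k\langle TE_kf,\Delta_{k+r}'g\rangle_V=\sum_k\sum_{I\in\mD_k}\langle\Pi_ITE_kf,\Pi_Ig\rangle_V,
$$
because only good intervals occur in $g$. It has the required bound by Proposition~\ref{prop:key}. The second part is of the same form for $T^*$, which satisfies the same hypotheses as $T$.

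Finally let $|j-k|\le r$, $h=\Delta_jf$ and $J\in\mD_k'$. The function $1_{3J}h$ is a sum of boundedly many functions $1_Ie$ on disjoint intervals $I$. By \eqref{eq:global}, and by \eqref{eq:far} for the interval $3J$,
$$
 \|\Delta_J'Th\|_V^2\lesssim\|1_{3J}h\|_W^2+\int p_{3J}\,dW[h]\lesssim\int p_J\,dW[h].
$$
Summing over $J$ gives $\|\Delta_k'T\Delta_jf\|_V\lesssim\|\Delta_jf\|_W$. The third part is now bounded by Cauchy--Schwarz, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
The kernels of $H_\epsilon$ satisfy the hypotheses of Theorem~\ref{thm:main}, and $\mT(H_\epsilon)\le\|H_\epsilon\|$. It remains to bound $\mA$ by $\mathcal N:=\sup_\epsilon\|H_\epsilon\|$. We use the standard commutator argument, compare \cite{LT}.

Fix an interval $I$, let $z=c_I+i|I|$, and consider the unimodular function $\theta(x)=(x-z)/(x-\bar z)$. The commutator $[\theta,H_\epsilon]$ has norm at most $2\mathcal N$, and its kernel is
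$$
 \frac{(x-y)^2}{(x-y)^2+\epsilon^2}\cdot\frac{2i|I|}{(x-\bar z)(y-\bar z)}.
$$
Restrict to $x\in Y_1$ and $y\in Y_2$, where $Y_1$ and $Y_2$ are disjoint bounded Borel sets, and let $\epsilon\to0$. The limit is an operator of rank at most $N$ and norm at most $2\mathcal N$. Computing its Hilbert--Schmidt norm, we find that
$$
 \frac1{|I|^2}\iint_{Y_1\times Y_2}p_I(x)p_I(y)\tr\big(dV(x)dW(y)\big)\le N\mathcal N^2.
$$
Divide $[-m,m)$ into intervals of length $2^{-m}$, and assign each of them at random to $Y_1$ or $Y_2$. Two points in different intervals form a pair in $Y_1\times Y_2$ with probability $1/4$. Taking expectations and letting $m\to\infty$, we obtain $\mA^2\le4N\mathcal N^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comm}]
Consider the column vectors $\xi=(1,-b)^t$ and $\eta=(\bar b,1)^t$, and let $dW=\xi\xi^*d\sigma$ and $dV=\eta\eta^*d\rho$. The maps $f\mapsto\xi^*f$ and $g\mapsto\eta^*g$ are unitary from $L_2(W)$ and $L_2(V)$ onto $L_2(\sigma)$ and $L_2(\rho)$. Since $\eta(x)^*\xi(y)=b(x)-b(y)$, they carry $H_\epsilon$ to $[b,H_\epsilon]$. The stated conditions are those of Theorem~\ref{thm:hilbert}.
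\end{proof}

\section{A Hardy inequality with absolute values}\label{sec:hardy}

We end with the result from linear algebra which was used in Lemma~\ref{lem:hardy}. Taking absolute values of the entries of a matrix destroys any bound on its rank. For triangular matrices, such a bound can still be exploited, one dimension at a time.

\begin{prop}\label{prop:hardy}
Let $e_1,\dots,e_n$ be vectors in a subspace of $\C^n$ of dimension at most $N$, and assume that
$$
 \sum_{i\le m}\sum_{j\ge m}|e_i(j)|^2\le1\qquad\text{for } m=1,\dots,n.
$$
Then the norm of the triangular matrix $(|e_i(j)|1_{i\le j})_{i,j}$ is bounded by a constant which depends only on $N$.
\end{prop}

\begin{proof}
For $N=1$ this is Muckenhoupt's form of Hardy's inequality~\cite{Mu}, which says that the norm of $(a_ib_j1_{i\le j})$ is at most an absolute constant times
$$
 \sup_m\Big(\sum_{i\le m}|a_i|^2\Big)^{1/2}\Big(\sum_{j\ge m}|b_j|^2\Big)^{1/2}.
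$$

Let $N\ge2$ and argue by induction. By continuity, we may assume that the subspace contains a vector $\alpha$ with no vanishing coordinate. Put $s_l:=\sum_{j\ge l}|\alpha_j|^2$. Let $h_n:=0$, and for $l<n$ define $h_l\in\C^n$ by
$$
 h_l(j):=\begin{cases}0,&j<l,\\(s_{l+1}/s_l)^{1/2},&j=l,\\-\bar\alpha_l\alpha_j(s_ls_{l+1})^{-1/2},&j>l.\end{cases}
$$
The vectors $h_1,\dots,h_{n-1}$ are orthonormal and orthogonal to $\alpha$. For each $i$, the vectors $h_i,\dots,h_{n-1}$ and $\alpha1_{[i,n]}$ form an orthogonal basis for the sequences supported on $[i,n]$. Moreover,
$$
 s_m\sum_{l<m}\frac{|\alpha_l|^2}{s_ls_{l+1}}=s_m\sum_{l<m}\Big(\frac1{s_{l+1}}-\frac1{s_l}\Big)\le1,
$$
so the matrix $(|h_l(j)|)_{l,j}$ has norm $\lesssim1$ by the case $N=1$.

Expanding in these bases, we have
\begin{equation}\label{eq:expand}
 e_i(j)1_{i\le j}=a_i\alpha_j1_{i\le j}+\sum_{l\ge i}e_i'(l)h_l(j),\qquad e_i'(l):=(e_i,h_l),
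\end{equation}
for some scalars $a_i$. The linear map $e\mapsto e'$ annihilates $\alpha$, so the $e_i'$ lie in a subspace of dimension at most $N-1$. They satisfy the hypothesis by Bessel's inequality. By induction, the last term in \eqref{eq:expand} is dominated entrywise by a product of two non-negative matrices of norm $\lesssim1$.

Now restrict \eqref{eq:expand} to a corner $i\le m\le j$. There the left hand side has norm at most $1$, and the last term has norm $\lesssim1$. So the rank one matrix $(a_i\alpha_j)_{i\le m\le j}$ has norm $\lesssim1$, for every $m$. The case $N=1$ now bounds the matrix $(|a_i\alpha_j|1_{i\le j})$, and this completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh and P. Tchamitchian, The solution of the Kato square root problem for second order elliptic operators on $\R^n$. \emph{Ann. of Math.} 156 (2002), 633--654.

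\bibitem{ARR} P. Auscher, A. Ros\'en and D. Rule, Boundary value problems for degenerate elliptic equations and systems. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 951--1000.

\bibitem{BCTW} K. Bickel, A. Culiuc, S. Treil and B. Wick, Two weight estimates with matrix measures for well localized operators. \emph{Trans. Amer. Math. Soc.} 371 (2019), 6213--6240.

\bibitem{BW} K. Bickel and B. Wick, Well-localized operators on matrix weighted $L^2$ spaces. arXiv:1407.3819.

\bibitem{Bl} S. Bloom, A commutator theorem and weighted BMO. \emph{Trans. Amer. Math. Soc.} 292 (1985), 103--122.

\bibitem{CT} A. Culiuc and S. Treil, The Carleson embedding theorem with matrix weights. arXiv:1508.01716.

\bibitem{DJ} G. David and J.-L. Journ\'e, A boundedness criterion for generalized Calder\'on--Zygmund operators. \emph{Ann. of Math.} 120 (1984), 371--397.

\bibitem{DPS} K. Domelevo, S. Petermichl and K. A. \v{S}kreb, Failure of the matrix weighted bilinear Carleson embedding theorem. arXiv:1906.08715.

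\bibitem{Hy} T. Hyt\"onen, The two-weight inequality for the Hilbert transform with general measures. \emph{Proc. Lond. Math. Soc.} 117 (2018), 483--526.

\bibitem{La} M. Lacey, Two-weight inequality for the Hilbert transform: a real variable characterization, II. \emph{Duke Math. J.} 163 (2014), 2821--2840.

\bibitem{LSSU} M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, Two-weight inequality for the Hilbert transform: a real variable characterization, I. \emph{Duke Math. J.} 163 (2014), 2795--2820.

\bibitem{LT} C. Liaw and S. Treil, Matrix measures and finite rank perturbations of self-adjoint operators. \emph{J. Spectr. Theory} 10 (2020), 1173--1210.

\bibitem{Mu} B. Muckenhoupt, Hardy's inequality with weights. \emph{Studia Math.} 44 (1972), 31--38.

\bibitem{NPST} F. Nazarov, S. Petermichl, K. A. \v{S}kreb and S. Treil, The matrix-weighted dyadic convex body maximal operator is not bounded. \emph{Adv. Math.} 410 (2022).

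\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, The $Tb$-theorem on non-homogeneous spaces. \emph{Acta Math.} 190 (2003), 151--239.

\bibitem{NV} F. Nazarov and A. Volberg, The Bellman function, the two-weight Hilbert transform, and embeddings of the model spaces $K_\theta$. \emph{J. Anal. Math.} 87 (2002), 385--414.

\bibitem{Ro} A. Ros\'en, A local $Tb$ theorem for matrix weighted paraproducts. arXiv:1411.3376.

\bibitem{SSU} E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, A two weight theorem for $\alpha$-fractional singular integrals with an energy side condition. \emph{Rev. Mat. Iberoam.} 32 (2016), 79--174.

\bibitem{TV} S. Treil and A. Volberg, Wavelets and the angle between past and future. \emph{J. Funct. Anal.} 143 (1997), 269--308.

\bibitem{Vo} A. Volberg, \emph{Calder\'on--Zygmund capacities and operators on nonhomogeneous spaces}. CBMS Regional Conference Series in Mathematics 100, Amer. Math. Soc., 2003.

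\end{thebibliography}

\end{document}
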